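\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathsf d}
\newcommand{\pp}{\mathsf p}
\newcommand{\pv}{\mathrm{p.v.}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Boundary regularity for forward-peaked radiative transfer]{Optimal boundary regularity for radiative transfer with forward-peaked Henyey--Greenstein scattering in $C^3$ domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

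\begin{abstract}
Let $D\subset\R^d$, $d\ge2$, be a bounded $C^3$ domain, not necessarily convex. We study the stationary radiative transfer equation in $D$ in the forward-peaked limit of Henyey--Greenstein scattering. This is a kinetic equation with a non-local collision operator of order one. We prove sharp two-sided estimates for non-negative solutions near an absorbing boundary, and we find the optimal H\"older regularity up to the boundary. At a grazing point the exponent is $(\pi+2\arctan k)/(3\pi-2\arctan k)$, where $k$ is the normal curvature of $\partial D$ along the ray divided by the scattering coefficient. Every exponent in $(0,1)$ occurs.
\end{abstract}

\maketitle

\section{Introduction}

The solution of a kinetic equation records how many particles occupy each position with each velocity. At a wall, data can be prescribed only for velocities that enter the domain. Solutions therefore tend to be singular on the grazing set, where the velocity is tangent to the wall, however smooth the data are. The exact order of this singularity was found recently for diffusive collision operators. Much less is known for non-local ones.

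Assume $d\ge2$ and let $\Sp$ be the unit sphere of $\R^d$. The standard model for the scattering of light in biological tissue is the Henyey--Greenstein phase function \cite{HG}
$$
P_b(\theta,\theta')=\frac{1-b^2}{|\Sp|\,|b\theta-\theta'|^{d}},\qquad \theta,\theta'\in\Sp,
$$
with $b\in(0,1)$ close to $1$. If the scattering rate is $\sigma/(1-b)$ and $b\uparrow1$, the collision operator converges to $\sigma\cI$, where
$$
\cI\psi(\theta)=\pv\int_\Sp\big(\psi(\theta')-\psi(\theta)\big)j(\theta,\theta')\,d\theta',\qquad j(\theta,\theta')=\frac{A_d}{|\theta-\theta'|^{d}},\quad A_d=\frac2{|\Sp|};
$$
see \cite{LL,AS}. The operator $\cI$ is a spherical version of $\Delta^{1/2}:=-(-\Delta)^{1/2}$. For a domain $D$ with outer unit normal $n$, put
$$
\Gamma_-=\{(x,\theta)\in\partial D\times\Sp:\theta\cdot n(x)<0\},\qquad \Gamma_0=\{(x,\theta)\in\partial D\times\Sp:\theta\cdot n(x)=0\}.
$$
The radiative transfer equation with absorption $a$, source $f$ and in-flow $g$ reads
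\begin{equation}\label{e:rte}
\theta\cdot\nabla_xu-\sigma(x)\cI u+a(x)u=f\quad\text{in }D\times\Sp,\qquad u=g\quad\text{on }\Gamma_-.
\end{equation}

In the whole space, the smoothing effect of this equation was proved by Alonso and Sun \cite{AS} and by Gomez, Pinaud and Ryzhik \cite{GPR}. In a half-space, Alonso and Cuba \cite{AC} obtained interior regularity and a fractional Sobolev gain up to the boundary. Sharp boundary exponents are known in two neighbouring settings.
\begin{itemize}
\item For kinetic Fokker--Planck equations, where the collision operator is $\Delta_v$, Kim and Weidner \cite{KW1} proved that solutions with prescribed in-flow are $C^{1/2}$ up to the grazing set in the kinetic metric, and in general no better. The exponent is the same in all smooth domains. See \cite{HJV,Sil} for earlier results and \cite{KW2,KW3} for later ones.
\item Profeta and Simon \cite[Theorem A]{PS} found the persistence exponent of integrated stable processes on the line. If $L$ is a Cauchy process with drift and $\chi=\Pp(L_1<0)$, their result says that the probability that $1+\int_0^\cdot L_s\,ds$ stays positive up to time $t$ is comparable to $t^{-\chi/(2-\chi)}$ as $t\to\infty$.
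\end{itemize}
We know of no earlier two-sided boundary estimate or optimal H\"older exponent for \eqref{e:rte}, even in a ball. Our aim is to find both in every bounded $C^3$ domain.

We now fix the setting. Let $D$ be a bounded connected $C^3$ open set. Let $\sigma\in C^2_b(\R^d)$ satisfy $\sigma_0:=\inf\sigma>0$, and let $a\ge0$, $f$ and $g$ be bounded Borel functions. Let $\Theta$ be the Markov process on $\Sp$ with transition density $P_{e^{-t}}$. It is rotation invariant, its generator is $\cI$ and its jump kernel is $j$. Let $X$ solve $\dot X_t=-\Theta_t/\sigma(X_t)$. Then $Z=(X,\Theta)$ has generator
$$
\cL=-\sigma^{-1}\theta\cdot\nabla_x+\cI .
$$
Put $\tau=\inf\{t>0:X_t\notin D\}$ and $M_t=\exp(-\int_0^t(a/\sigma)(X_s)ds)$. By the solution of \eqref{e:rte} we mean
\begin{equation}\label{e:fk}
u(z)=\E_z\Big[M_\tau\,g(Z_\tau)+\int_0^\tau M_t\,(f/\sigma)(Z_t)\,dt\Big],\qquad z=(x,\theta)\in D\times\Sp .
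\end{equation}
Lemma \ref{l:sol} identifies this function with the distributional solution.

Let $\delta$ be the signed distance to $\partial D$, positive in $D$. Extend $n$ to a vector field in $C^2_b(\R^d)$ that equals $-\nabla\delta$ near $\partial D$, and set $w(z)=\theta\cdot n(x)$. For $z\in\Gamma_0$, let $\kappa(z)=-\theta\cdot\nabla^2\delta(x)\theta$ be the normal curvature in the direction $\theta$. Thus $\kappa=1/R$ for a ball of radius $R$. Define
$$
p(z)=\pp\Big(\frac{\kappa(z)}{\sigma(x)}\Big),\qquad \pp(k)=\frac{\pi+2\arctan k}{3\pi-2\arctan k}\in(0,1).
$$
Let $p_-$ and $p_+$ be the minimum and maximum of $p$ on $\Gamma_0$. Extend $p$ in any way to a Lipschitz function from $\R^d\times\Sp$ to $[p_-,p_+]$, and put
$$
H(z)=\frac{\delta(x)+w(z)_+^2}{\big(\sqrt{\delta(x)}+|w(z)|\big)^{2-p(z)}} .
$$
Finally, with $\Pi_\theta$ the orthogonal projection onto $\theta^\perp$, the kinetic distance is
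$$
\dd(z,z')=|\theta-\theta'|+|x-x'|+|\Pi_\theta(x-x')|^{1/2}.
$$
The following two theorems are our main results.

\begin{theorem}\label{t:decay}
\emph{(i)} Let $x_0\in\partial D$ and $r>0$. If $g(x,\cdot)=0$ for all $x\in\partial D\cap B(x_0,2r)$, then
$$
|u|\le C(r)\big(\|f\|_\infty+\|g\|_\infty\big)H\qquad\text{on }(D\cap B(x_0,r))\times\Sp .
$$
\emph{(ii)} If $f,g\ge0$ and $u\not\equiv0$, then $u\ge cH$ on $D\times\Sp$ for some $c=c(u)>0$.

In particular, $\E_z\tau\asymp H(z)$ on $D\times\Sp$.
\end{theorem}

\begin{theorem}\label{t:holder}
If $g\in C^2_b(\R^d\times\Sp)$, then for all $z,z'\in D\times\Sp$,
$$
|u(z)-u(z')|\le C\big(\|f\|_\infty+\|g\|_{C^2}\big)\,\dd(z,z')^{p(z)} .
$$
In particular, $u$ extends to $\overline D\times\Sp$ and is H\"older continuous there, with exponent $p_-$ in $\theta$ and $p_-/2$ in $x$.
\end{theorem}

\begin{corollary}\label{c:limb}
Let $(x_0,\theta_0)\in\Gamma_0$, $p=p(x_0,\theta_0)$ and $n=n(x_0)$. Suppose that $f,g\ge0$, that $g\in C_b^2$ vanishes near $\{x_0\}\times\Sp$, and that $u\not\equiv0$. Then, for small $\mu>0$,
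$$
u(x_0-\mu n,\theta_0)\asymp\mu^{p/2},\qquad u\big(x_0,\sqrt{1-\mu^2}\,\theta_0+\mu n\big)\asymp\mu^{p}.
$$
Hence the exponent in Theorem \ref{t:holder} cannot be increased at any grazing point.
\end{corollary}

\begin{remark}
Let $\sigma$ be constant. The exponent is $1/3$ on flat parts of the boundary. In a ball of radius $R$ it is $\pp(1/(\sigma R))$, and in a spherical shell of inner radius $R$ we have $p_-=\pp(-1/(\sigma R))$. For $\sigma R=1$ these values are $3/5$ and $1/7$. So the optimal regularity depends on the radius even among balls, and no positive exponent works for all smooth domains.
\end{remark}

\begin{remark}
The reason for this dependence is a balance of scales. Along a path of length $s$, scattering turns the direction by an angle of order $\sigma s$, while the normal turns by $\kappa s$. Curvature therefore survives in the blow-up limit as a drift. With diffusive scattering the first angle is of order $\sqrt s$, and curvature disappears. Curvature appears as a force in the boundary layer analysis of Wu and Guo \cite{WG}. For elliptic equations, a critical drift is known to change boundary exponents \cite{FR}, and direction-dependent exponents occur for non-symmetric stable processes \cite{CS}.
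\end{remark}

\begin{remark}
The second estimate in Corollary \ref{c:limb} is a limb darkening law for the emerging light. If $\kappa(x_0,\theta_0)\ne0$, it gives $\sigma(x_0)=-\kappa\tan\frac{2\pi p}{1+p}$. Thus one non-negative illumination determines $\sigma$ on the unlit curved part of $\partial D$, without any knowledge of $a$.
\end{remark}

\begin{remark}
We treat only the stationary equation, and we do not prove that the ratios in Corollary \ref{c:limb} converge.
\end{remark}

Our method comes from the work of Song, Wu and Wu \cite{SWW} on regional fractional Laplacians with critical killing, which builds on \cite{BBC,CKSV}. They transplant a harmonic profile from the tangent half-space and show that the resulting error has lower order. They absorb this error by adding or subtracting a slightly higher power, and then turn the two barriers into exit estimates by Dynkin's formula.

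For \eqref{e:rte} the error made by passing to the tangent half-space is not of lower order. We repair this by putting the curvature into the model operator and letting the profile vary with both position and direction. The profile is no longer a power function, so we need its two-sided bounds and its dependence on the curvature. Its homogeneity $\pp(k)$ is the exponent of \cite{PS} for the drift $-k$. Our formula for it is a renormalized version, with drift, of an integral noted in \cite[Section 2]{PS}.

Section 2 collects facts about $Z$ and introduces the profile. Section 3 contains the perturbation argument, whose main step is Proposition \ref{p:pert}. The main results are proved in Section 4. The profile is constructed in Appendix A, and an interior estimate is proved in Appendix B.

Constants $c,C>0$ may change from line to line. Unless stated otherwise, they depend only on $D,\sigma,a$, the chosen extensions and parameters fixed earlier. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. The supremum norm is denoted by $\|\cdot\|$.

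\section{Preliminaries}

Since $\|\Pi_\theta-\Pi_{\theta'}\|\le2|\theta-\theta'|$, the function $\dd$ is symmetric and satisfies the triangle inequality up to constant factors. We often use that
\begin{equation}\label{e:exp}
s^{\alpha}\asymp s^{\alpha'}\qquad\text{if }0<s\lesssim1\text{ and }|\alpha-\alpha'|\lesssim s .
\end{equation}

For $\ell\in(0,1]$ define
$$
\eta_\ell=\inf\{t:|\Theta_t-\Theta_0|\ge\ell\},\qquad T_\ell=\inf\{t:|\Theta_t-\Theta_{t-}|>\ell\},
$$
$$
J_\ell\psi(x,\theta)=\int_{|\theta'-\theta|>\ell}\psi(x,\theta')j(\theta,\theta')\,d\theta'.
$$
The rate $J_\ell1$ is a constant of size at most $C/\ell$. By symmetry, the principal value of $\int_{|\theta'-\theta|\le\ell}(\theta'-\theta)j\,d\theta'$ is a multiple of $\theta$ of size $O(\ell)$. Hence Taylor's formula gives
\begin{equation}\label{e:small}
\Big|\pv\int_{|\theta'-\theta|\le\ell}(\psi(\theta')-\psi(\theta))j(\theta,\theta')\,d\theta'\Big|\lesssim\ell\,\|\psi\|_{C^2}.
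\end{equation}
The path of $X$ started from $(x,\theta)$ has length $s_t=\int_0^t\sigma(X_v)^{-1}dv\le t/\sigma_0$, and
\begin{equation}\label{e:cone}
|X_t-(x-s_t\theta)|<\ell s_t\qquad\text{for }0<t\le\eta_\ell .
\end{equation}

\begin{lemma}\label{l:basic}
Uniformly in the starting point, we have:
\begin{enumerate}
\item[(i)] $\Pp(\eta_\ell\le t)\le Ct/\ell$, and so $\E e^{-\lambda\eta_\ell}\le C/(\lambda\ell)$;
\item[(ii)] $\Pp(\eta_\ell>t)\ge c(\ell,t)>0$;
\item[(iii)] $\E\tau\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a smooth $\psi:\Sp\to[0,1]$ that vanishes at $\Theta_0$, equals $1$ outside $B(\Theta_0,\ell)$ and has $\|\psi\|_{C^2}\lesssim\ell^{-2}$. Then $|\cI\psi|\lesssim1/\ell$ by \eqref{e:small}, and Dynkin's formula applies.

(ii) By Meyer's construction \cite{Mey}, $\Theta$ agrees before $T_\varepsilon$ with a process that has no jumps larger than $\varepsilon$, and $T_\varepsilon$ is an exponential time independent of that process. Dynkin's formula for $|\cdot-\Theta_0|^2$ and \eqref{e:small} show that the latter process moves a distance $\ell$ before time $t$ with probability at most $C\varepsilon t/\ell^2$. Take $\varepsilon$ small.

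(iii) By (ii) and \eqref{e:cone}, there is $t_0$ with $\Pp(\tau\le t_0)\ge c$. Now use the Markov property.
\end{proof}

Thus $\|u\|\lesssim\|f\|+\|g\|$, and $h:=(f-au)/\sigma$ is bounded. Since $\delta(X_t)$ has derivative $(w/\sigma)(Z_t)$ near $\partial D$, we have $(X_\tau,\Theta_{\tau-})\in\Gamma_-\cup\Gamma_0$. This point equals $Z_\tau$ almost surely, by quasi-left continuity. The strong Markov property and integration by parts give, for $\lambda\ge0$ and stopping times $T\le\tau$,
\begin{equation}\label{e:mart}
u(z)=\E_z\Big[e^{-\lambda T}u(Z_T)+\int_0^Te^{-\lambda t}(\lambda u+h)(Z_t)\,dt\Big],
\end{equation}
where $u(Z_\tau)$ means $g(Z_\tau)$.

Let $G_\lambda\psi(z)=\E_z\int_0^\infty e^{-\lambda t}\psi(Z_t)dt$ be the resolvent of $Z$ in the whole space. The next result is proved in Appendix B.

\begin{prop}\label{p:res}
There is $\lambda_0\ge1$ such that, for $\lambda\ge\lambda_0$, $\gamma\in(0,1)$ and bounded Borel $\psi$, we have $(\lambda-\cL)G_\lambda\psi=\psi$ in distributions and
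$$
|G_\lambda\psi(z)-G_\lambda\psi(z')|\le C(\gamma)\,\lambda^{\gamma-1}\dd(z,z')^\gamma\|\psi\|,\qquad z,z'\in\R^d\times\Sp .
$$
\end{prop}

\begin{lemma}\label{l:sol}
The function $u$ is continuous in $D\times\Sp$ and solves the equation in \eqref{e:rte} in distributions. Conversely, suppose $a$ and $f$ are continuous. Then $u$ coincides with any bounded continuous distributional solution that extends continuously to $\Gamma_-\cup\Gamma_0$ with values $g$.
\end{lemma}

\begin{proof}
Let $\psi_\lambda=(\lambda u+h)1_{D\times\Sp}$. Since $\tau\ge\sigma_0\delta(x)$, \eqref{e:mart} with $T=\tau$ gives
$$
|u-G_\lambda\psi_\lambda|\lesssim(\|f\|+\|g\|)e^{-\lambda\sigma_0\delta(x)}.
$$
So, as $\lambda\to\infty$, we have $G_\lambda\psi_\lambda\to u$ and $\cL G_\lambda\psi_\lambda=\lambda(G_\lambda\psi_\lambda-u)-h\to-h$ locally uniformly in $D\times\Sp$. This proves the first claim.

The converse is not used later. Given a solution $v$, let $v_\varepsilon$ be a smooth average of $v$ over the rigid motions within $\varepsilon$ of the identity. These motions act transitively on $\R^d\times\Sp$ and commute with $\cI$ and $\theta\cdot\nabla_x$. So $v_\varepsilon$ is smooth, and Friedrichs' commutator lemma gives $\cL v_\varepsilon\to(av-f)/\sigma$ locally uniformly. Apply Dynkin's formula to $M_tv_\varepsilon(Z_t)$ in $\{\delta>1/m\}$. Letting $\varepsilon\to0$ and then $m\to\infty$ yields \eqref{e:fk}.
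\end{proof}

We end this section with the harmonic profile. For $k\in\R$, the model operator on $\{(y,w):y>0,\ w\in\R\}$ is
$$
L_k=w\,\partial_y-k\,\partial_w+\Delta_w^{1/2}.
$$
Put $\varrho=\varrho(y,w)=\sqrt y+|w|$. With $p=\pp(k)$, $\omega=(i-k)/2$ and $\nu=(1-p)/2$, define
\begin{equation}\label{e:Phi}
\Phi_k(y,w)=\im\int_0^\infty\big[(\omega+ws+ys^2)^{-\nu}-\omega^{-\nu}\big]\frac{ds}{s^{1+p}},\qquad y\ge0,
\end{equation}
using principal branches. The following is proved in Appendix A.

\begin{prop}\label{p:profile}
For $y>0$, the function $\Phi_k(y,w)$ is smooth in $(k,y,w)$ and $L_k\Phi_k=0$. Uniformly for $k$ in bounded sets, and with $p=\pp(k)$,
\begin{gather}
\Phi_k\asymp\varrho^{p-2}(y+w_+^2),\label{e:size}\\
|\partial_k^m\partial_w^l\Phi_k|\lesssim\varrho^{p-l}(1+|\log\varrho|)^m\qquad(m+l\le2),\label{e:der}\\
|\partial_y\Phi_k|\lesssim\varrho^{p-2},\qquad|\Delta_w^{1/2}\Phi_k|\lesssim\varrho^{p-1}.\label{e:der2}
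\end{gather}
\end{prop}

\section{Perturbation arguments for $C^3$ domains}

Fix $\delta_0\in(0,1)$ such that $\delta$ is $C^3$ and $n=-\nabla\delta$ on $\{|\delta|\le\delta_0\}$.

\subsection{Local analysis near the boundary}
We call $z=(x,\theta)\in D\times\Sp$ \emph{$R$-deep} if $B(x-s\theta,sR)\subset D$ for all $0<s\le R$. Every point is $R$-deep for small enough $R$. The next lemma says that $H$ is small near any point that is not deep.

\begin{lemma}\label{l:deep}
Let $0<R\le\Lambda\le\delta_0/4$ and $z,z'\in D\times\Sp$. If $z$ is not $R$-deep and $\dd(z,z')\le\Lambda$, then $H(z')\lesssim\Lambda^{p(z')}$.
\end{lemma}

\begin{proof}
There is $s\in(0,R]$ with $\delta(x-s\theta)<sR$. In particular $\delta(x)<2R$. Write $w=w(z)$ and $w'=w(z')$. Taylor's formula gives $\delta(x)+sw\le CsR$. Therefore $w\le CR$ and $\delta(x)\lesssim R(R+|w|)$.

Next, $x'-x=s'\theta+\xi$ with $|s'|\le\Lambda$ and $|\xi|\le\Lambda^2$. Hence $|w'-w|\lesssim\Lambda$ and $\delta(x')\le\delta(x)+\Lambda|w|+C\Lambda^2$. With $\rho'=\sqrt{\delta(x')}+|w'|$, we obtain
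$$
\delta(x')+(w'_+)^2\lesssim\Lambda(\Lambda+\rho').
$$
If $\rho'\ge\Lambda$, then $H(z')\lesssim\Lambda(\rho')^{p(z')-1}\le\Lambda^{p(z')}$. Otherwise $H(z')\le(\rho')^{p(z')}\le\Lambda^{p(z')}$.
\end{proof}

\subsection{Perturbation of the harmonic profile}
On the strip $\{0<\delta\le\delta_0\}\times\Sp$ define
$$
y=\sigma(x)\delta(x),\qquad k=-\frac{\theta\cdot\nabla^2\delta(x)\theta}{\sigma(x)},\qquad\rho=\varrho(y,w),\qquad F(z)=\Phi_{k(z)}(y(x),w(z)).
$$
The function $F$ is bounded, positive, $C^1$ in $x$ and smooth in $\theta$. The Lipschitz functions $\pp(k(z))$ and $p(z)$ agree on $\Gamma_0$, and the distance from $z$ to $\Gamma_0$ is $O(\rho)$. So \eqref{e:exp} and \eqref{e:size} give
\begin{equation}\label{e:FH}
F\asymp H .
\end{equation}
Until the end of this section, $p$ stands for $\pp(k(z))$. Fix $p_0\in(0,1/4]$ such that $2p_0\le p\le1-2p_0$ throughout the strip.

Each of the three terms of $L_k\Phi_k$ can be as large as $\rho^{p-1}$. We now show that $\cL F$ is of lower order.

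\begin{prop}\label{p:pert}
If $0<\delta(x)<\delta_0$ and $\rho\le1/2$, then $|\cL F(z)|\lesssim1+\rho^{3p/2-1}$.
\end{prop}

\begin{proof}
Fix $z$. The symbols $y,w,k$ without arguments refer to this point.

\textbf{Step I: transport.} Let $Y=-\sigma^{-1}\theta\cdot\nabla_x$. Then $Yy=w+O(y)$, $Yw=-k$ and $Yk=O(1)$. By \eqref{e:der} and \eqref{e:der2},
\begin{equation}\label{e:transp}
YF=w\,\partial_y\Phi_k-k\,\partial_w\Phi_k+O(1).
\end{equation}

\textbf{Step II: the main part of the scattering.} Parametrize the directions near $\theta$ by
$$
\theta(\xi)=\sqrt{1-|\xi|^2}\,\theta+\xi,\qquad\xi\in\theta^\perp,\ |\xi|<1/2 .
$$
In this chart $j\,d\theta'=A_d|\xi|^{-d}(1+O(|\xi|^2))d\xi$, and the density is radial. Write $k(\xi)$, $w(\xi)$ and $F(\xi)$ for the values at $(x,\theta(\xi))$. Since $F$ is bounded,
$$
\cI F(z)=A_d\,\pv\int_{|\xi|<1/2}\frac{F(\xi)-F(0)}{|\xi|^d}\,d\xi+O(1).
$$
Put $e=\Pi_\theta n(x)$. Then $|e|^2=1-w^2$ and
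\begin{equation}\label{e:wxi}
w(\xi)=w\sqrt{1-|\xi|^2}+\xi\cdot e,\qquad|w(\xi)-w-\xi\cdot e|\le\rho|\xi|^2 .
\end{equation}
Split $F(\xi)=\Phi_k(y,w+\xi\cdot e)+E_1(\xi)+E_2(\xi)$, where
\begin{align*}
E_1(\xi)&=\Phi_k(y,w(\xi))-\Phi_k(y,w+\xi\cdot e),\\
E_2(\xi)&=\Phi_{k(\xi)}(y,w(\xi))-\Phi_k(y,w(\xi)).
\end{align*}
The number $A_d=\Gamma(d/2)\pi^{-d/2}$ is the normalizing constant of $\Delta^{1/2}$ on $\R^{d-1}$. Hence
$$
A_d\,\pv\int_{\theta^\perp}\frac{\Phi_k(y,w+\xi\cdot e)-\Phi_k(y,w)}{|\xi|^d}\,d\xi=|e|\,\Delta_w^{1/2}\Phi_k=\Delta_w^{1/2}\Phi_k+O(w^2\rho^{p-1}).
$$
The last error is $O(1)$. The part $|\xi|\ge1/2$ of this integral is also $O(1)$, since $p\le1-2p_0$.

\textbf{Step III: the term $E_1$.} If $|\xi|\le\rho/4$, then $\varrho(y,\cdot)\asymp\rho$ between $w+\xi\cdot e$ and $w(\xi)$. So \eqref{e:der} and \eqref{e:wxi} give $|E_1|\lesssim\rho^p|\xi|^2$.

For larger $\xi$ we use that $\Phi_k(y,\cdot)$ is $p$-H\"older uniformly in $y$, because $|\partial_w\Phi_k|\lesssim|w|^{p-1}$. This gives $|E_1|\lesssim\rho^p|\xi|^{2p}\le\rho^p|\xi|^{p/2}$. Therefore
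$$
\int_{|\xi|<1/2}\frac{|E_1(\xi)|}{|\xi|^d}\,d\xi\lesssim1+\rho^p\int_{\rho/4}^\infty s^{p/2-2}ds\lesssim1+\rho^{3p/2-1}.
$$

\textbf{Step IV: the term $E_2$.} We have $E_2(\xi)=(k(\xi)-k)I(\xi)$, where
$$
I(\xi)=\int_0^1(\partial_k\Phi)_{k+s(k(\xi)-k)}(y,w(\xi))\,ds .
$$
If $|\xi|>\rho/4$, then $\varrho(y,w(\xi))\le5|\xi|$. By \eqref{e:der}, $|E_2|\lesssim|\xi|^{1+p_0}$, and this region contributes $O(1)$.

If $|\xi|\le\rho/4$, then \eqref{e:der} gives $|I(0)|\lesssim1$ and $|I(\xi)-I(0)|\lesssim|\xi|/\rho$. So $E_2$ is a linear function of $\xi$ plus $O(|\xi|^2/\rho)$. The linear function has principal value zero, and the remainder contributes $O(1)$.

Steps II--IV show that $\cI F=\Delta_w^{1/2}\Phi_k+O(1+\rho^{3p/2-1})$. Adding \eqref{e:transp} and using $L_k\Phi_k=0$ completes the proof.
\end{proof}

\subsection{The barriers}
Put $q=1+p_0$. Then
\begin{equation}\label{e:q}
qp-1\le-p_0,\qquad\tfrac32p-qp\ge p_0/2 .
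\end{equation}
Fix $\varepsilon>0$ such that $\varepsilon F^{q-1}\le1/2$ on the strip, and define
$$
F_1=F+\varepsilon F^q,\qquad F_2=F-\varepsilon F^q .
$$
By \eqref{e:FH}, both functions are comparable to $H$.

\begin{lemma}\label{l:barrier}
There is $\rho_0>0$ such that $\cL F_1\ge1$ and $\cL F_2\le-1$ whenever $0<\delta(x)<\delta_0$ and $\rho\le\rho_0$.
\end{lemma}

\begin{proof}
Writing $F'=F(x,\theta')$, we have
$$
\cL(F^q)=qF^{q-1}\cL F+\int_\Sp\big[(F')^q-F^q-qF^{q-1}(F'-F)\big]j(\theta,\theta')\,d\theta'.
$$
By convexity the bracket is non-negative, and it is at least $c(F')^q$ where $F'\ge2F$.

We use the chart of Step II above. Let $A\ge8$ and $A\rho\le1/4$, and consider the ball $|\xi-A\rho e|\le\rho$. There $A\rho/2\le w(\xi)\le\varrho(y,w(\xi))\le2A\rho$ and $|k(\xi)-k|\lesssim A\rho$. By \eqref{e:size} and \eqref{e:exp}, $F(\xi)\ge c_1(A\rho)^p$ with $c_1$ independent of $A$. On the other hand $F(0)\le c_2\rho^p$. Fix $A$ with $c_1A^{2p_0}\ge2c_2$. Then $F'\ge2F$ on the ball, and the $j$-measure of the ball is comparable to $1/\rho$. Together with Proposition \ref{p:pert}, this gives
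$$
\cL(F^q)\ge c\rho^{qp-1}-C(1+\rho^{3p/2-1}).
$$
By \eqref{e:q}, as $\rho\to0$ the term $\rho^{qp-1}$ tends to infinity and dominates $1+\rho^{3p/2-1}$, uniformly in $z$. The lemma follows.
\end{proof}

\section{Proofs of the main theorems}

Fix $r_0\in(0,1/4)$ so small that $r_0^2<\delta_0/2$ and that $\rho\le\rho_0$ on the set $U_1$ below. Define the following subsets of $D\times\Sp$:
\begin{align*}
U_1&=\{\delta<r_0^2,\ |w|<r_0\},&U_1'&=\{\delta<r_0^2/2,\ |w|<r_0/2\},\\
U_2&=\{\delta<r_0^2,\ w<-r_0/4\},&U_2'&=\{\delta<r_0^2/2,\ w\le-r_0/2\}.
\end{align*}
Outside $U_1'\cup U_2'$ we have $H\asymp1$. Let $\tau_U\le\tau$ denote the exit time of $Z$ from $U$.

\begin{lemma}\label{l:exit}
Let $(U,U')=(U_i,U_i')$ with $i\in\{1,2\}$. For $z\in U'$,
$$
\Pp_z(\tau_U<\tau)\lesssim\E_z\tau_U\asymp\E_z[\tau_U\wedge1]\asymp H(z).
$$
\end{lemma}

\begin{proof}
Take $\chi\in C_b^2(\R^d\times\Sp)$ with $\chi\ge0$, $\chi=0$ on $U'$ and $\chi=1$ on $(D\times\Sp)\setminus U$. Since $\cL\chi$ is bounded, Dynkin's formula gives
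$$
\Pp_z(\tau_U<\tau)\le\E_z\chi(Z_{\tau_U})\lesssim\E_z\tau_U .
$$
By the Markov property and Lemma \ref{l:basic}(iii),
$$
\E_z\tau_U\le\E_z[\tau_U\wedge1]+C\,\Pp_z(\tau_U>1)\lesssim\E_z[\tau_U\wedge1].
$$

If $i=1$, let $(v_1,v_2)=(F_1,F_2)$. If $i=2$, let $v_1=v_2=\delta$, so that $\cL v_1=\cL v_2=w/\sigma$. In both cases $v_1$ and $v_2$ are bounded and non-negative on the strip, and on $U$ we have
$$
v_1\asymp v_2\asymp H,\qquad\cL v_1\ge-C,\qquad\cL v_2\le-c .
$$
Let $\tau_m=\tau_U\wedge\inf\{t:\delta(X_t)\le1/m\}$. Up to time $\tau_m$, the continuous process $X$ stays in a compact subset of the strip, so Dynkin's formula applies to $v_1$ and $v_2$. It gives $c\,\E_z\tau_m\le v_2(z)$, and hence $\E_z\tau_U\lesssim H(z)$. It also gives
$$
v_1(z)\le\E_zv_1(Z_{\tau_m})+C\,\E_z\tau_U .
$$
On $\{\tau_U=\tau\}$ we have $Z_{\tau_m}\to(X_\tau,\Theta_{\tau-})\in\Gamma_-\cup\Gamma_0$. Since $H$ tends to zero at such points, $v_1(Z_{\tau_m})\to0$ on this event. By bounded convergence,
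$$
H(z)\lesssim\Pp_z(\tau_U<\tau)+\E_z\tau_U\lesssim\E_z\tau_U .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:decay}]
(i) For $z\in U_i'$, Lemmas \ref{l:basic}(iii) and \ref{l:exit} give
$$
\E_z\tau\le\E_z\tau_{U_i}+C\,\Pp_z(\tau_{U_i}<\tau)\lesssim H(z).
$$
The bound $\E_z\tau\lesssim H(z)$ also holds at all other points, since $H\asymp1$ there. If $|x-x_0|<r$, then $g(Z_\tau)\ne0$ forces $\tau\ge\sigma_0r$. Hence
$$
|u(z)|\le\frac{\|f\|}{\sigma_0}\E_z\tau+\frac{\|g\|}{\sigma_0r}\E_z\tau\le C(r)(\|f\|+\|g\|)H(z).
$$

(ii) In this part constants may depend on $u$. For every stopping time $T$,
\begin{equation}\label{e:super}
u(z)\ge\E_z[M_Tu(Z_T);\,T<\tau].
\end{equation}

We first show that $u>0$. Recall that $u$ is continuous by Lemma \ref{l:sol}. Suppose $u(x_1,\theta_1)=0$. Taking $T=T_\ell$ in \eqref{e:super} and using the L\'evy system formula, we get $\E\int_0^{T_\ell\wedge\tau}J_\ell u(Z_t)dt=0$. Thus $J_\ell u(x_1,\theta_1)=0$ for every $\ell$, which means that $u(x_1,\cdot)\equiv0$. So the zero set of $u$ has the form $N\times\Sp$, with $N$ closed in $D$.

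Let $x_1\in N$ and $0<|x_2-x_1|<\delta(x_1)$. Start $Z$ at $x_1$ with direction $(x_1-x_2)/|x_1-x_2|$, and let $T$ be the time at which $s_T=|x_1-x_2|$. By \eqref{e:cone} and Lemma \ref{l:basic}(ii), with positive probability $T<\tau$ and $X_T$ lies in any prescribed neighbourhood of $x_2$. By \eqref{e:super}, $X_T\in N$ almost surely on this event. Hence $x_2\in N$, and $N$ is open. Since $D$ is connected and $u\not\equiv0$, the set $N$ is empty.

It follows that $u$ has a positive lower bound on each set $\{\delta\ge s\}$ with $s>0$. Now let $z\in W:=\{0<\delta<r_0^2,\ w\ge r_0/2\}$. For small fixed $\ell$ and $t_0$, on $\{\eta_\ell>t_0\}$ we have $w(Z_t)\ge r_0/4$ for all $t\le t_0$. On this event $t_0<\tau$ and $\delta(X_{t_0})\ge c$. So $u\ge c$ on $W$, by \eqref{e:super} and Lemma \ref{l:basic}(ii). This proves $u\ge cH$ outside $U_1'\cup U_2'$.

Finally let $z\in U_i'$ and $U=U_i$. From any point of $U$, jumps into $\{w>1/2\}$ occur at a rate bounded below. Such a jump leaves $U$ and lands in $W$. By \eqref{e:super}, the L\'evy system formula and Lemma \ref{l:exit},
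$$
u(z)\ge c\,\E_z\int_0^{\tau_U}M_t\,dt\ge c\,\E_z[\tau_U\wedge1]\ge cH(z).
$$
The last assertion of the theorem is the case $a=0$, $f=\sigma$, $g=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:holder}]
By Dynkin's formula, $u-g$ is the solution with zero in-flow and source $f-\theta\cdot\nabla_xg+\sigma\cI g-ag$. So we may assume that $g=0$ and $\|f\|\le1$. Then $|u|\lesssim H$ and $|h|\lesssim1$.

Fix $\gamma\in(p_+,1)$ and an integer $m$ with $\gamma(1-1/m)\ge p_+$. Let $z\ne z'$, and put $r=\dd(z,z')$ and $p=p(z)$. Let $R$ be the largest of the numbers $2^{-l}/\lambda_0$, $l\ge0$, for which both $z$ and $z'$ are $R$-deep.

\textbf{Step I: growth.} We claim that
\begin{equation}\label{e:growth}
|u(z'')|\lesssim\Lambda^p\qquad\text{if }z''\in D\times\Sp,\ \dd(z,z'')\le\Lambda\text{ and }\Lambda\ge R\vee r .
\end{equation}
This is clear if $\Lambda$ is bounded below. If $\Lambda$ is small, then one of $z,z'$ is not $2R$-deep, and $z''$ is within distance $C\Lambda$ of that point. Lemma \ref{l:deep} gives $|u(z'')|\lesssim\Lambda^{p(z'')}$, and \eqref{e:exp} proves the claim.

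If $r\ge R$, the theorem follows from \eqref{e:growth} with $\Lambda=r$. From now on we assume $r<R$ and put
$$
\ell=\frac R{2m},\qquad\lambda=\frac1R\Big(\frac Rr\Big)^{1/m}\ge\lambda_0,\qquad\widetilde G\psi=\E_\cdot\int_0^{T_\ell}e^{-\lambda t}\psi(Z_t)\,dt .
$$

\textbf{Step II: regularity of $\widetilde G$.} Split the time axis at the successive jumps larger than $\ell$. The strong Markov property and the L\'evy system formula give
$$
G_\lambda\psi=\widetilde G\psi+G_\lambda J_\ell\widetilde G\psi .
$$
Since $\|J_\ell\widetilde G\psi\|\lesssim\|\psi\|/(\ell\lambda)\lesssim\|\psi\|$, Proposition \ref{p:res} yields
\begin{equation}\label{e:tildeG}
|\widetilde G\psi(z)-\widetilde G\psi(z')|\lesssim\lambda^{\gamma-1}r^\gamma\|\psi\| .
\end{equation}

\textbf{Step III: localization.} Start the process at $z^*\in\{z,z'\}$ and let $T=T_\ell\wedge\eta_R\wedge\sigma_0R$. By \eqref{e:cone} and deepness, $T<\tau$. Moreover, for a large constant $A$, the set
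$$
B=\{z''\in D\times\Sp:\dd(z,z'')\le AR\}
$$
contains $Z_t$ for all $t<T$, and it contains $Z_T$ if $T<T_\ell$. By \eqref{e:growth}, on $B$ we have
$$
|u|\lesssim R^p,\qquad|J_\ell u|\lesssim\int_\ell^2(R+s)^ps^{-2}ds\lesssim R^{p-1}.
$$
Hence the function $\psi=(\lambda u+h+J_\ell u)1_B$ satisfies $\|\psi\|\lesssim\lambda R^p$.

Apply \eqref{e:mart}, and compute the contribution of the event $\{T=T_\ell\}$ by the L\'evy system formula. This gives
$$
u(z^*)=\E\int_0^Te^{-\lambda t}\psi(Z_t)\,dt+\E\big[e^{-\lambda T}u(Z_T);\,T<T_\ell\big].
$$
Consequently
\begin{equation}\label{e:loc}
|u(z^*)-\widetilde G\psi(z^*)|\lesssim R^p\,\E\big[e^{-\lambda T};\,T<T_\ell\big].
\end{equation}
Consider the successive times at which $\Theta$ has moved by at least $\ell$ since the previous such time. Before $T_\ell$, each of these moves has length at most $2\ell$. So on $\{\eta_R<T_\ell\}$, at least $m$ of them have been made by time $\eta_R$. By Lemma \ref{l:basic}(i) and the strong Markov property,
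$$
\E\big[e^{-\lambda T};\,T<T_\ell\big]\le e^{-\lambda\sigma_0R}+\Big(\frac C{\lambda\ell}\Big)^m\lesssim(\lambda R)^{-m}=\frac rR .
$$
Combining this with \eqref{e:tildeG} and \eqref{e:loc}, we conclude that
$$
|u(z)-u(z')|\lesssim R^p\Big[(\lambda r)^\gamma+\frac rR\Big]\lesssim R^p\Big(\frac rR\Big)^{\gamma(1-1/m)}\le r^p .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:limb}]
By Theorem \ref{t:decay}, $u\asymp H$ near $\{x_0\}\times\Sp$. By Theorem \ref{t:holder}, this comparison extends to the boundary. Evaluate $H$ at the two points in question and use \eqref{e:exp}. Both points are at distance comparable to $\sqrt\mu$ and $\mu$, respectively, from $(x_0,\theta_0)$ in the metric $\dd$, and $u(x_0,\theta_0)=0$. This gives the last assertion.
\end{proof}

\appendix

\section{Proof of Proposition \ref{p:profile}}

Let $|k|\le k_0$ and $\phi=\arg\omega=\pi/2+\arctan k$. Then $p=\phi/(2\pi-\phi)$, which implies
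\begin{equation}\label{e:angles}
(\nu+p)\phi=\pi p,\qquad\nu\phi=p(\pi-\phi).
\end{equation}
Put $K(\zeta)=(\omega+\zeta)^{-\nu}$ and $\mathbb H=([0,\infty)\times\R)\setminus\{0\}$. A change of variables in \eqref{e:Phi} gives
\begin{equation}\label{e:hom}
\Phi_k(r^2y,rw)=r^p\,\Phi_k(y,w),\qquad r>0 .
\end{equation}

\textbf{Step I: derivatives.} Choose $\beta\in(0,\pi/4)$ such that $2\beta\le\phi\le\pi-\beta$ for all $|k|\le k_0$. The sector $\Sigma=\{0\le\arg\zeta\le\pi+\beta\}$ makes an angle of at least $\beta$ with $-\omega$. So $K$ continues holomorphically from the upper half-plane to a neighbourhood of $\Sigma$, and $|\omega+\zeta|\asymp1+|\zeta|$ on $\Sigma$.

If $0\le\arg s\le\beta$, then $\zeta=s(w+ys)\in\Sigma$. The integrand in \eqref{e:Phi} is $O(|s|^{-p})$ at zero and $O(|s|^{-1-p})$ at infinity. We may therefore rotate the path of integration to the ray $\arg s=\beta$. On this ray
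$$
|\zeta|\asymp|w||s|+y|s|^2 .
$$
For $(y,w)$ in a compact subset of $\mathbb H$, it follows that $1+|\zeta|\gtrsim1+|s|$. Hence all $w$-derivatives of the integrand obey the same two bounds, and each derivative in $k$ costs only a factor $1+|\log|s||$. Thus $\partial_k^m\partial_w^l\Phi_k$ is jointly continuous on $[-k_0,k_0]\times\mathbb H$.

Differentiating \eqref{e:hom} and then taking $r=1/\varrho$ proves \eqref{e:der}. It follows that $\Delta_w^{1/2}\Phi_k$ is jointly continuous on the same set and is $O(\varrho^{p-1})$. For $y>0$ we have $1+|\zeta|\gtrsim1+|s|^2$ locally uniformly, so we may also differentiate in $y$ any number of times.

\textbf{Step II: the equation.} We return to real $s$, fix $y>0$ and write $\zeta=ws+ys^2$. The function $K$ is bounded and holomorphic in the closed upper half-plane. Its Poisson extension is therefore $K(\cdot+it)$, and $\Delta^{1/2}K=iK'$ on $\R$. Since $2\nu=1-p$,
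$$
s^{-1-p}L_k[K(\zeta)]=-\nu s^{-p}(\omega+\zeta)^{-\nu-1}(ws+2\omega)=-\partial_s\big[s^{2\nu}K(\zeta)\big].
$$
We may apply $L_k$ under the integral sign. For the non-local term this follows from Fubini's theorem, because
$$
\int_0^\infty|K(\zeta+sv)+K(\zeta-sv)-2K(\zeta)|\frac{dv}{v^2}\lesssim s(1+|\zeta|)^{-1-\nu}.
$$
We obtain $L_k\Phi_k=-\im y^{-\nu}=0$.

The identity $w\,\partial_y\Phi_k=k\,\partial_w\Phi_k-\Delta_w^{1/2}\Phi_k$ now shows that $\partial_y\Phi_k$ extends continuously to $[-k_0,k_0]\times\mathbb H$. Together with \eqref{e:hom}, this completes the proof of \eqref{e:der2}.

\textbf{Step III: boundary values.} By scaling and analytic continuation,
$$
\int_0^\infty[(1+\alpha s)^{-\nu}-1]s^{-1-p}ds=-B\alpha^p,\qquad\alpha\in\mathbb C\setminus(-\infty,0],
$$
where $B>0$. Take $\alpha=\pm1/\omega$, whose arguments are $-\phi$ and $\pi-\phi$. With $B'=B|\omega|^{-\nu-p}$, we find
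$$
\Phi_k(0,1)=B'\sin((\nu+p)\phi),\qquad\Phi_k(0,-1)=B'\sin((\nu+p)\phi-\pi p).
$$
By \eqref{e:angles}, $\Phi_k(0,w)=B'\sin(\pi p)\,w_+^p$. The equation at $(0,-1)$ then gives
\begin{equation}\label{e:hopf}
\partial_y\Phi_k(0,-1)=B'\sin(\pi p)\,\big(\Delta^{1/2}w_+^p\big)(-1)>0 .
\end{equation}

\textbf{Step IV: positivity.} For $\zeta\ge0$ we have $0<\arg(\omega+\zeta)\le\phi$. Also $(1+\nu)\phi<\pi$ by \eqref{e:angles}. Hence
$$
\im K'(\zeta)=\nu|\omega+\zeta|^{-\nu-1}\sin\big((1+\nu)\arg(\omega+\zeta)\big)>0 .
$$
So $\Phi_k>0$ on $\mathbb H\cap\{w\ge0\}$.

For $w<0$, Step III and \eqref{e:der2} give $|\Phi_k|\lesssim y|w|^{p-2}$. Suppose that $\Phi_k\le0$ somewhere in $(0,1]\times\R$. Then the minimum of $\Phi_k$ over $[0,1]\times\R$ is attained at a point with $y>0$ and $w<0$. At this point $w\,\partial_y\Phi_k\ge0$, $\partial_w\Phi_k=0$ and $\Delta_w^{1/2}\Phi_k>0$. This contradicts $L_k\Phi_k=0$. By \eqref{e:hom}, $\Phi_k>0$ for all $y>0$.

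In view of \eqref{e:hopf}, the ratio $\Phi_k/(y+w_+^2)$ extends to a positive continuous function on the compact set $[-k_0,k_0]\times\{\varrho=1\}$. Now \eqref{e:size} follows from \eqref{e:hom}. \qed

\section{Proof of Proposition \ref{p:res}}

We use Simon's scaling method \cite{Sim}. Blow-up arguments of this kind were applied to non-local kinetic equations by Imbert and Silvestre \cite{IS}. Write $[v]_\gamma=\sup|v(z)-v(z')|/\dd(z,z')^\gamma$.

\textbf{Step I: reduction to an a priori estimate.} If $\Theta$ starts at $e_1$ and $O\in SO(d)$, then $O\Theta$ is the same process started at $Oe_1$. The solution of $\dot X=-O\Theta/\sigma(X)$ is $C^2$ in $(X_0,O)$, with derivatives bounded by $Ce^{Ct}$. So there is $\lambda_0\ge1$ such that $v=G_\lambda\psi\in C_b^2$ whenever $\psi\in C_b^2$ and $\lambda\ge\lambda_0$. By Dynkin's formula and the Markov property, $(\lambda-\cL)v=\psi$. In particular $\|v\|\le\|\psi\|/\lambda$ and $\|\cL v\|\le2\|\psi\|$.

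We shall prove that
\begin{equation}\label{e:apriori}
[v]_\gamma\le C\big(r^{-\gamma}\|v\|+r^{1-\gamma}\|\cL v\|\big),\qquad v\in C_b^2(\R^d\times\Sp),\ 0<r\le1 .
\end{equation}
Taking $r=1/\lambda$ then proves the proposition for $\psi\in C_b^2$. The estimate bounds the total variation of the measure $G_\lambda(z,\cdot)-G_\lambda(z',\cdot)$, so it extends to bounded Borel $\psi$. The distributional identity extends by the monotone class theorem.

\textbf{Step II: blow-up.} Suppose \eqref{e:apriori} fails. Then there are $v_m$ and $r_m$ with
$$
[v_m]_\gamma=1,\qquad r_m^{-\gamma}\|v_m\|+r_m^{1-\gamma}\|\cL v_m\|\to0 .
$$
Choose $z_m,z_m'$ such that $s_m=\dd(z_m,z_m')>0$ and $|v_m(z_m)-v_m(z_m')|\ge s_m^\gamma/2$. Then $s_m/r_m\to0$, and so $s_m\to0$ and $s_m^{1-\gamma}\|\cL v_m\|\to0$. After a rigid motion, which replaces $\sigma$ by a function $\sigma_m$ with the same bounds, we have $z_m=(0,e_1)$. We may assume that $\sigma_m(0)\to\sigma_*>0$.

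For $b=(t,\xi,\zeta)\in\R\times\R^{d-1}\times\R^{d-1}$ with $|\zeta|<1/s_m$, define
$$
\Psi_m(b)=\Big((-s_mt,-s_m^2\xi),\ \big(\sqrt{1-s_m^2|\zeta|^2},\,s_m\zeta\big)\Big),\qquad V_m=\frac{v_m\circ\Psi_m-v_m(z_m)}{s_m^\gamma}.
$$
On compact sets, $\dd(\Psi_m(b),\Psi_m(b'))/s_m$ is at most $C|b-b'|^{1/2}$, and it converges to
$$
\dd_0(b,b')=|\zeta-\zeta'|+|t-t'|+|\xi-\xi'-(t-t')\zeta|^{1/2}.
$$
So a subsequence of $V_m$ converges locally uniformly to a function $V$ with $|V(b)-V(b')|\le\dd_0(b,b')^\gamma$. The points $\Psi_m^{-1}(z_m')$ are bounded, so $V$ is not constant.

We claim that, in distributions,
\begin{equation}\label{e:flat}
\partial_tV+\zeta\cdot\nabla_\xi V+\sigma_*\Delta_\zeta^{1/2}V=0 .
\end{equation}
Let $\varphi\in C_c^\infty$ and $\varphi_m=\varphi\circ\Psi_m^{-1}$, extended by zero. Test $\sigma_m\cL(v_m-v_m(z_m))$ against $\varphi_m$, and use the symmetry of $\cI$. In the new coordinates,
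$$
-s_m\theta\cdot\nabla_x=\sqrt{1-s_m^2|\zeta|^2}\,\partial_t+\zeta\cdot\nabla_\xi .
$$
Moreover $(s_m\cI\varphi_m)\circ\Psi_m\to\Delta_\zeta^{1/2}\varphi$ pointwise. Indeed, jumps shorter than $\varepsilon s_m$ contribute $O(\varepsilon)$ by \eqref{e:small}, and the remaining integral converges after a change of variables. Finally, for $x$ in the projection of the support of $\varphi_m$ and all $\theta\in\Sp$,
$$
|s_m\cI\varphi_m|\lesssim\Big(1+\frac{|\theta-e_1|}{s_m}\Big)^{-d},\qquad\frac{|v_m-v_m(z_m)|}{s_m^\gamma}\lesssim\Big(1+\frac{|\theta-e_1|}{s_m}\Big)^{\gamma}.
$$
Since $\gamma<1$ and $\Sp$ has dimension $d-1$, dominated convergence applies. As $s_m^{1-\gamma}\|\cL v_m\|\to0$, we obtain \eqref{e:flat}.

\textbf{Step III: a Liouville theorem.} We first show that every bounded continuous solution $W$ of \eqref{e:flat} is constant. The equation is invariant under translations in $(t,\xi)$ and under the maps $(t,\xi,\zeta)\mapsto(t,\xi+t\alpha,\zeta+\alpha)$. Averaging over these maps, we may assume that $W$ is smooth, with derivatives bounded on bounded time intervals. Let $L$ be the Cauchy process with generator $\sigma_*\Delta^{1/2}$, and put $Q=\int_0^1L_s\,ds$. By It\^o's formula and scaling,
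$$
W(t,\xi,\zeta)=\E\,W\big(t+T,\ \xi+T\zeta+T^2Q,\ \zeta+TL_1\big),\qquad T>0 .
$$
The pair $(Q,L_1)$ has a density, because its characteristic function $\exp(-\sigma_*\int_0^1|s\alpha+\alpha'|ds)$ is integrable in $(\alpha,\alpha')$. Changing $(\xi,\zeta)$ translates this density by $O(1/T)$. Letting $T\to\infty$ and using the continuity of translations in $L^1$, we see that $W$ depends only on $t$. By \eqref{e:flat} it is constant.

Apply this to $V(t,\xi+\alpha,\zeta)-V(t,\xi,\zeta)$, which is bounded by $|\alpha|^{\gamma/2}$. It is a constant that is additive in $\alpha$ and grows sublinearly, so it is zero. Thus $V$ does not depend on $\xi$. The same argument now applies to $V(t,\zeta+\alpha)-V(t,\zeta)$ and shows that $V$ does not depend on $\zeta$. By \eqref{e:flat}, $V$ is constant. This contradicts Step II and proves \eqref{e:apriori}. \qed

\end{document}
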